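\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathcal E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\eps}{\varepsilon}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\Etop}{\mathcal E_{\mathrm{top}}}

\title{Non-universal dynamical exponents for the Glauber dynamics of tree-indexed Markov chains, with application to the Ising and Potts models}
\author{Claude}
\date{Autonomous unpublished manuscript}

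\begin{document}
\maketitle

\begin{abstract}
We study the Glauber dynamics of a Markov chain indexed by the $b$-ary tree of height $h$, at distance $\eps\ge0$ below the Kesten--Stigum threshold. In the absence of spin-flip symmetry, physicists predict that critical slowing down is governed by the root $a$ of the mode-coupling equation $\Gamma(1-a)^2/\Gamma(1-2a)=\lambda$, where $\lambda$ is a static third-moment parameter. We prove this prediction for asymmetric two-state chains and for the three-state Potts chain, whenever $\lambda<1$ and reconstruction is impossible at the threshold. We first obtain upper and lower recursive inequalities for the resolvent of the dynamics, which agree to second order. We then deduce that the relaxation time is $\min(h,1/\eps)^{1/a+o(1)}$ and that the autocorrelation of the root decays like $t^{-a+o(1)}$. As applications, the dynamical exponent of the Ising model in a field takes every value in $(2,\infty)$, and that of the three-state Potts model on trees of large degree is $2.5299\ldots$.
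\end{abstract}

\section{Introduction}

A Markov chain indexed by a tree describes a trait which each individual transmits, with noise, to its $b$ daughters. For $b=2$ it is a bifurcating Markov chain with conditionally independent sisters. If $\theta$ is the second eigenvalue of the transition matrix, the fluctuations of the chain change nature at the Kesten--Stigum threshold $b\theta^2=1$; see \cite{KS,Guyon,BDG}. The law of the chain is also a Gibbs measure on the tree, and its Glauber dynamics slows down as $b\theta^2$ approaches $1$. We determine the exponent of this slowing down for chains without spin-flip symmetry.

\subsection{The model}

Fix $b\ge2$. Let $\G_r$ be the $r$th generation of the $b$-ary tree with root $o$, let $\T_n=\G_0\cup\dots\cup\G_n$, and let $u^-$ be the mother of $u$. Let $\nu$ be a positive probability on a finite set $S$, and put
\[
P(s,s')=\theta\,\mathbf 1_{s=s'}+(1-\theta)\nu(s').
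\]
We denote by $\mu_n$ the law of $(X_u)_{u\in\T_n}$ when $X_o$ has law $\nu$ and the daughters of each $u$ independently receive states with law $P(X_u,\cdot)$. We consider two cases, each with a parameter $\lambda$:
\begin{equation}\label{cases}
\begin{cases}
S=\{+,-\},\quad \zeta=\nu(+)-\nu(-), & \lambda=2\zeta^2/(1-\zeta^2);\\
|S|=3,\quad \nu\text{ uniform}, & \lambda=1/2.
\end{cases}
\end{equation}
The first is the Ising model in a field, and the second is the Potts model. We fix $\theta_c=\pm b^{-1/2}$, assume that $P$ has positive entries at $\theta=\theta_c$, and take
\[
\theta=\theta_c\sqrt{1-\eps},\qquad 0\le\eps\le\tfrac12 .
\]
In the Glauber dynamics on $\T_h$, each spin is resampled at rate one from its conditional law under $\mu_h$. Its relaxation time $\trel(h,\eps)$ is the inverse of its spectral gap.

For the symmetric Ising model ($\zeta=0$), Berger, Kenyon, Mossel and Peres \cite{BKMP} proved that $\trel$ is bounded if $b\theta^2<1$ and exponential in $h$ if $b\theta^2>1$; see also \cite{MSW}. Ding, Lubetzky and Peres \cite{DLP} proved $ch^2\le\trel\le Ch^C$ at the threshold. They asked for the exact power, with $2$ as the candidate. For colorings and for the hard-core model, the slowdown has been located at large degree \cite{TVVY,RSVVY}, without a critical exponent. Bounds by non-matching powers of $h$ were obtained for a kinetically constrained model in \cite{CMRT}. The critical mixing exponent of the zero-field Sherrington--Kirkpatrick model, which is again symmetric, was determined recently in \cite{SK}.

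Since Sompolinsky and Zippelius \cite{SZ}, physicists have expected the exponent at such transitions to be non-universal once the symmetry is broken. Correlations should decay like $t^{-a}$, where $a\in(0,1/2)$ solves the equation of mode-coupling theory \cite{Gotze},
\begin{equation}\label{mct}
\frac{\Gamma(1-a)^2}{\Gamma(1-2a)}=\lambda .
\end{equation}
Caltagirone et al.\ \cite{CFL} express $\lambda$ through static cumulants; see \cite{CPR} for Potts spins and \cite{PRR} for sparse graphs. The values in \eqref{cases} are those given by this recipe. These derivations are not rigorous, nor is the one given in \cite{PR} for kinetically constrained models on trees. We know of no earlier rigorous determination of the exponent for the models \eqref{cases} with $\lambda>0$.

The left-hand side of \eqref{mct} decreases strictly from $1$ to $0$ on $(0,1/2)$, because $\Gamma'/\Gamma$ is increasing. Thus $a$ is well defined under the first of our two hypotheses.

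\begin{itemize}
\item[(H1)] $0<\lambda<1$.
\item[(H2)] Reconstruction is impossible at $\theta=\theta_c$: for every function $\varphi$ on $S$,
$\Var\bigl(\E[\varphi(X_o)\mid X_u,\,u\in\G_r]\bigr)\to0$ as $r\to\infty$.
\end{itemize}

Hypothesis (H2) is purely static. It says that $\theta_c$ is the true critical point. Section \ref{app} lists cases in which it is known.

\subsection{Definitions}

Let $V$ be the space of functions on $S$ with $\nu$-mean zero, so that $P\varphi=\theta\varphi$ on $V$. We write $|\cdot|$ for the $L^2(\nu)$ norm on $V$ and on its tensor powers. For $\varphi\in V$, define $J\varphi\in V\otimes V$ by $\langle J\varphi,\chi\otimes\chi'\rangle=\nu(\varphi\chi\chi')$. It is the projection on $V\otimes V$ of the function $\varphi(s)\mathbf 1_{s=s'}/\nu(s)$. Hence, in both cases \eqref{cases},
\begin{equation}\label{J}
|J\varphi|^2=\sum_{s}\varphi(s)^2-2|\varphi|^2=2\lambda|\varphi|^2 .
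\end{equation}

We write $\widehat F(y)=\int_0^\infty e^{-yt}F(t)\,dt$. We call $F$ \emph{completely monotone} (CM) if $F(t)=\int e^{-xt}\kappa(dx)$ for a finite positive measure $\kappa$ on $[0,\infty)$. In that case $y\widehat F(y)$ is nondecreasing and at most $F(0)$, and $y\widehat F(y)^2\le\widehat{F^2}(y)$ by Jensen's inequality.

\begin{definition}[System and response]
A \emph{system} consists of a Euclidean space $\mathcal H$, a nonnegative quadratic form $\EE(f)=\langle f,Lf\rangle$ on it, and a linear map $D$ from $\mathcal H$ to another Euclidean space. Its \emph{response} is the operator $K(t)=De^{-tL}D^*$. We put $Q_y(f)=y\|f\|^2+\EE(f)$ for real $y$. The \emph{product} of several systems is their tensor product, equipped with the sum of the operators $L$ and the tensor product of the maps $D$.
\end{definition}

Inequalities between operators are in the sense of quadratic forms, and scalars stand for multiples of the identity. For $y>0$,
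\begin{equation}\label{var}
\langle\varphi,\widehat K(y)\varphi\rangle=\max_f\ \bigl\{2\langle Df,\varphi\rangle-Q_y(f)\bigr\}.
\end{equation}

Let $\mu_n^s$ be the law of the chain on $\T_n$ when $X_o$ has law $P(s,\cdot)$. For a function $f$ on $S^{\T_n}$, let $\nabla f(x)$ be the vector of the increments of $f$ over all single-spin changes of $x$. Put
\[
\EE_\mu(f)=\mu(|\nabla f|^2)\quad(\mu=\mu_n\text{ or }\mu_n^s),\qquad
Df=\mu_n(f\mid X_o=\cdot)-\mu_n(f)\in V .
\]
Note that $D$ vanishes on constants and that $\langle Df,\varphi\rangle=\mu_n(\varphi(X_o)f)$. We denote by $K_n$ the response of the system formed by the $\mu_n$-centered functions, $\EE_{\mu_n}$ and $D$. The response $K_n^s$ is defined in the same way from $\mu_n^s$, with the same map $D$.

Constants $c,C>0$ may depend on $b$, $\nu$, $\theta_c$ and on exponents fixed beforehand, and $C_r$ may also depend on $r$. They never depend on $n$, $h$, $y$ or $\eps$.

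Since $P$ is positive, $\EE_{\mu_n}$, $\EE_{\mu_n^s}$ and the Dirichlet form of the Glauber dynamics agree up to constant factors. So do the variances under $\mu_n$ and $\mu_n^s$. The three spectral gaps are therefore comparable. By \eqref{var}, so are $\langle\varphi,\widehat K_n\varphi\rangle$, $\langle\varphi,\widehat K_n^s\varphi\rangle$ and the Laplace transform of the autocorrelation of $\varphi(X_o)$.

\subsection{Objectives}

Throughout, $\ell=\min(h,1/\eps)$. Under (H1) and (H2), we shall prove:
\begin{itemize}
\item that $\trel(h,\eps)=\ell^{\,1/a+o(1)}$ as $\ell\to\infty$ (Theorem \ref{main});
\item that the stationary autocorrelation of the root is $t^{-a+o(1)}$ up to times of order $\ell^{\,1/a-o(1)}$ (Theorem \ref{auto}).
\end{itemize}
We shall then deduce unconditional results for the Ising and Potts models (Corollaries \ref{ising} and \ref{potts}).

The starting point is taken from Bitseki Penda, Djellout and Guillin \cite{BDG}. They control sums over a generation by conditioning on one generation after another and, following Guyon \cite{Guyon}, by sorting individuals according to their common ancestors. At the threshold, every generation contributes equally. This produces the extra factor $r$ in their critical bounds.

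Here that factor becomes a large parameter. We pass from height $n$ to height $n+r$ by conditioning on the first $r$ generations, which makes the subtrees independent. The conditioning causes an error of the same order as the contribution of one generation, so it would spoil the exponent if $r=1$. But the error is $O(\sqrt r)$, while the main term is proportional to $r$. We obtain in this way two inequalities which together form a rigorous version of
\[
\widehat K_{n+r}\approx\widehat K_n+\frac{b-1}{b}\,r\,\bigl(\lambda\widehat{K_n^2}-y\widehat K_n^{\,2}\bigr).
\]
For $K_n(t)=t^{-a}$, the bracket vanishes exactly when \eqref{mct} holds.

Two other ideas come from earlier work. Bounding a resolvent variationally with terms of low degree goes back to Landim, Quastel, Salmhofer and Yau \cite{LQSY}. The static analogue of the above expansion underlies the reconstruction results of \cite{Sly,LN}.

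Section \ref{moments} contains the moment estimates and the two recursive inequalities. In Section \ref{resolvent} we solve these inequalities and prove the main theorems. Section \ref{app} treats the examples. The two longer computations are deferred to Appendix \ref{A}, and Appendix \ref{B} collects elementary tools.

\section{Moment estimates and recursive inequalities}\label{moments}

\subsection{Sums over one generation}

Fix $r\ge1$ and put $\sigma_r=(1-1/b)r$. For distinct $u,v\in\G_r$ whose last common ancestor lies in $\G_d$, put
\[
e_{uv}=\theta^{2r-d},\qquad \rho_{uv}=\theta^{2(r-d)} .
\]
Sums over $\{u,v\}$ run over unordered pairs of distinct vertices of $\G_r$. We write $\E$ for the expectation when $X_o$ has law $\nu$, and $\E^s,\Var^s$ when it has law $P(s,\cdot)$.

\begin{lemma}\label{mom}
Let $\varphi,\chi,\chi'\in V$ with $|\varphi|=1$.
\begin{itemize}
\item[(i)] $\E[\chi(X_v)\mid X_u]=\rho_{uv}\chi(X_u)$ and
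$\E[\varphi(X_o)\chi(X_u)\chi'(X_v)]=e_{uv}\langle J\varphi,\chi\otimes\chi'\rangle$.
\item[(ii)] $\sigma_r-C_r\eps\le2\sum_{\{u,v\}}e_{uv}^2\le\sigma_r$ and
$\sum_{\{u,v\}}(e_{uv}^2+|\theta^re_{uv}|)\rho_{uv}\le C$.
\item[(iii)] The variable $Y=\theta^{r+1}\sum_{u\in\G_r}\varphi(X_{u^-})$ satisfies $\Var^s(Y)\ge\sigma_r-C-C_r\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), condition on the spin of the common ancestor and use reversibility.

For (ii), exactly $\frac{b-1}{2b}b^{2r-d}$ pairs have their last common ancestor in $\G_d$. They contribute $\frac{b-1}{2b}(1-\eps)^{2r-d}$ to $\sum e_{uv}^2$, and at most $b^{-(r-d)/2}$ to the second sum. Now sum over $0\le d<r$.

For (iii), the conditional expectation of $Y$ given the spins of $\T_d$, for $d<r$, is
$(1-\eps)^{r-d}\theta^d\sum_{w\in\G_d}\varphi(X_w)$.
Sisters are conditionally independent. Hence the $d$th increment of this martingale has variance
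\[
(1-\eps)^{2r-d}\,\E^s\bigl[(P\varphi^2-\theta^2\varphi^2)(X_{w^-})\bigr]=(1-\eps)^{2r-d}\bigl(1-\theta^2+O(|\theta|^d)\bigr),
\]
where $w\in\G_d$ and $X_{o^-}=s$. Summing over $0\le d<r$ gives the claim.
\end{proof}

\subsection{The upper inequality}

Cut $\T_{n+r}$ into its top $\T_{r-1}$, whose configuration we call $\omega$, and the $b^r$ subtrees of height $n$ rooted in $\G_r$. Given $\omega$, the subtrees are independent, with laws $\mu_n^{\omega(u^-)}$. For $f$ on $S^{\T_{n+r}}$, let
\[
f(\omega,\cdot)=\sum_{A\subset\G_r}f_A^\omega
\]
be the Hoeffding decomposition for this product law. Thus $f_A^\omega$ belongs to the product over $u\in A$ of the systems defining $K_n^{\omega(u^-)}$. For $A=\emptyset$ it is a number, on which $D^{\otimes\emptyset}$ is the identity and $\EE$ vanishes. Let $\Etop$ be the part of $\EE_{\mu_{n+r}^s}$ coming from the spins of the top. Then, for all real $y$,
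\begin{equation}\label{split}
y\,\E^s[f^2]+\EE_{\mu^s_{n+r}}(f)=\Etop(f)+\E^s\sum_AQ_y(f_A^\omega).
\end{equation}

\begin{lemma}\label{rep}
Let $s\in S$, $m\in[0,1]$ and $\varphi\in V$ with $|\varphi|=1$. There are tensors $\psi_A^\omega\in V^{\otimes A}$, with $|\psi_A^\omega|\le C_r$, such that for every $f$,
\begin{equation}\label{repeq}
\Bigl|\langle Df,\varphi\rangle-\E^s\sum_A\langle\psi_A^\omega,D^{\otimes A}f_A^\omega\rangle\Bigr|\le C_r\,\Etop(f)^{1/2}.
\end{equation}
Moreover, with $Y$ as in Lemma \ref{mom},
\begin{align*}
\E^s|\psi_\emptyset^\omega|^2&=m^2\Var^s(Y),\\
\sum_{|A|=1}|\psi_A^\omega|^2&\le(1-\eps)^r-2m\Var^s(Y)+C_rm^2,\\
\sum_{|A|=2}|\psi_A^\omega|^2&\le\lambda\sigma_r+C\sqrt r+C_rm .
\end{align*}
\end{lemma}

\begin{proof}
See Section \ref{A1}.
\end{proof}

\begin{prop}\label{up}
Let $G$ be CM, with $\widehat K_n^s\le\widehat G$ on $(0,\infty)$ for all $s$. Then for all $s$, at every $y>0$ such that $y\widehat G(y)\le1$,
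\begin{equation}\label{upeq}
\widehat K_{n+r}^s\le\widehat G+\sigma_r\bigl(\lambda\widehat{G^2}-y\widehat G^2\bigr)+C\sqrt r\,\widehat{G^2}
+C_r\Bigl((\eps+y\widehat G)\widehat{G^2}+\sum_{l=3}^{b^r}\widehat{G^l}+1\Bigr).
\end{equation}
\end{prop}

\begin{proof}
Let $|\varphi|=1$. By \eqref{var}, \eqref{split}, \eqref{repeq} and Lemma \ref{tools}(iii),
\[
\langle\varphi,\widehat K^s_{n+r}(y)\varphi\rangle\le C_r+\E^s\sum_A|\psi_A^\omega|^2\,\widehat{G^{|A|}}(y),
\]
where $\widehat{G^0}(y)=1/y$. Choose $m=y\widehat G(y)$. The terms with $|A|\le1$ then add up to at most
\[
\widehat G-\Var^s(Y)\,y\widehat G^2+C_rm\,y\widehat G^2 .
\]
It remains to use Lemma \ref{mom}(iii), the inequality $y\widehat G^2\le\widehat{G^2}$, and the bounds of Lemma \ref{rep} for $|A|\ge2$.
\end{proof}

\subsection{The lower inequality}

\begin{prop}\label{low}
Let $F$ and $G$ be CM, with $0<F(0)\le1$ and $\widehat F\le\widehat G\le\widehat K_n$ on $(0,\infty)$. Let $y>0$ and $\delta\in(0,1]$, and put
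\[
B=(1+\delta)^{-2}\,\widehat{F^2}(y),\qquad\Lambda=\delta/F(0).
\]
Then, at the point $y$,
\begin{equation}\label{loweq}
\widehat K_{n+r}\ge(1-r\eps)\widehat G+\sigma_r\bigl(\lambda B-y\widehat G^2\bigr)
-C\Bigl(B+\sqrt{B\widehat G/\Lambda}\Bigr)-C_rB\Bigl(\eps+\frac1\Lambda+y\widehat G\Bigr).
\end{equation}
The constants do not depend on $F$, $G$ or $\delta$.
\end{prop}

\begin{proof}
See Section \ref{A2}.
\end{proof}

\section{Resolvent bounds and consequences}\label{resolvent}

For $\alpha\in(0,1/2)$ we compare the responses with the CM function
\[
g(t)=\int_0^1\alpha x^{\alpha-1}e^{-xt}\,dx .
\]
It satisfies $g(0)=1$ and $g(t)\le\kappa t^{-\alpha}$, where $\kappa=\Gamma(1+\alpha)$, and $g(t)\sim\kappa t^{-\alpha}$ at infinity. Therefore
\begin{equation}\label{g}
\widehat g(y)\le\kappa\,\Gamma(1-\alpha)\,y^{\alpha-1},\qquad
\widehat{g^2}(y)\le\kappa^2\,\Gamma(1-2\alpha)\,y^{2\alpha-1},
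\end{equation}
and in both inequalities the ratio of the two sides tends to $1$ as $y\to0$.

\subsection{Upper bound on the resolvent}

Hypothesis (H2) is used only in the next lemma.

\begin{lemma}\label{apriori}
Assume (H2). There is a constant $C_0$ with the following property. For every $\beta>0$ there are $t_0,\eps_0>0$ such that, for $\eps\le\eps_0$ and all $n,s,y$,
\[
\widehat K_n^s(y)\le\frac\beta y+\frac{C_0}{y+1/t_0}.
\]
\end{lemma}

\begin{proof}
Let $|\varphi|=1$. Put $M=\E[\varphi(X_o)\mid X_u,\,u\in\G_r]$ if $n\ge r$, and $M=0$ otherwise. By the Markov property, $\varphi(X_o)-M$ is orthogonal to every function of the generations $r,\dots,n$. Lemma \ref{top} thus gives
\[
|\langle Df,\varphi\rangle|\le\|M\|_2\Var(f)^{1/2}+C_r\,\EE_{\mu_n}(f)^{1/2}.
\]
Hence $\widehat K_n^s(y)\le C\sup_\varphi\|M\|_2^2/y+C_r$. By (H2), and by continuity in $\theta$ for fixed $r$, we can choose $r$ and then $\eps_0$ so that this is at most $\beta/y+C_r$.

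Also $y\widehat K_n^s(y)\le K_n^s(0)\le C_0/2$ for some constant $C_0$. Take $t_0=2C_r/C_0$. The first bound gives the claim for $y\le1/t_0$, and the second gives it for $y\ge1/t_0$.
\end{proof}

\begin{theorem}\label{upper}
Assume (H1) and (H2), and let $0<\alpha<a$. There are $\eps_0>0$ and a CM function $G$ with $G(t)\le Ct^{-\alpha}$ such that $\widehat K_n^s\le\widehat G$ on $(0,\infty)$, for all $n$, $s$ and $\eps\le\eps_0$.
\end{theorem}

\begin{proof}
Since $\alpha<a$, we have $\lambda\Gamma(1-2\alpha)<\Gamma(1-\alpha)^2$. By \eqref{g}, there are $c_1>0$ and $y_1\in(0,1]$ with
\[
\lambda\widehat{g^2}(y)-y\widehat g(y)^2\le-c_1\widehat{g^2}(y)\qquad(y\le y_1).
\]
Fix $r$ such that $c_1\sigma_r\ge C\sqrt r+2$, where $C$ is the constant in \eqref{upeq}. Put
\[
G(t)=G_1(t)+C_0e^{-t/t_0},\qquad G_1(t)=\vartheta\,g(t/\tau).
\]
Here $\vartheta\le1/2$ is a small constant depending on $r$, and $t_0$ is given by Lemma \ref{apriori} with $\beta=\vartheta y_1\widehat g(y_1)$. The constant $\tau$ is large and is chosen last.

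For $y\ge y_1/\tau$ we have $y\widehat G_1(y)\ge\beta$. The claim then follows from Lemma \ref{apriori}, for every $n$.

Let now $y\le y_1/\tau$. Then
\[
\widehat G_1(y)\ge\vartheta\tau\,\widehat g(1),\qquad\widehat{G_1^2}(y)\ge\vartheta^2\tau\,\widehat{g^2}(1).
\]
For $n<r$ we have $\widehat K^s_n\le C_r$, so the claim holds if $\tau$ is large. We proceed by induction from $n$ to $n+r$. If $\tau$ is large, then $y\widehat G\le2\vartheta$. Moreover $y\widehat G^2\ge y\widehat G_1^2$ and, for $2\le l\le b^r$,
\[
\widehat{G^l}\le\widehat{G_1^l}+C_rt_0\le\vartheta^{l-2}\,\widehat{G_1^2}+C_rt_0 .
\]
By scaling, $\lambda\widehat{G_1^2}-y\widehat G_1^2\le-c_1\widehat{G_1^2}$. Proposition \ref{up} therefore gives
\[
\widehat K_{n+r}^s\le\widehat G-\bigl(2-C_r(\eps+\vartheta)\bigr)\widehat{G_1^2}+C_r(1+t_0).
\]
We choose $\vartheta$ and $\eps_0$ so that $C_r(\eps_0+\vartheta)\le1$. For $\tau$ large, the right-hand side is then at most $\widehat G$.
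\end{proof}

\subsection{Lower bound on the resolvent}

The next result uses neither (H1) nor (H2). Under (H1), its condition on $\alpha$ means $\alpha>a$.

\begin{theorem}\label{lower}
Let $\alpha\in(0,1/2)$ satisfy $\lambda\Gamma(1-2\alpha)>\Gamma(1-\alpha)^2$. There are $c,\eps_0>0$ such that, for $h\ge1$, $\eps\le\eps_0$ and $0<y\le1$,
\[
\widehat K_h(y)\ge c\,\bigl(y+\ell^{-1/\alpha}\bigr)^{\alpha-1}.
\]
\end{theorem}

\begin{proof}
For $\gamma\in(0,1]$ put $G_\gamma(t)=\vartheta e^{-\gamma t}g(t)$, where $\vartheta\le1$ will be small. With $x=y+\gamma$, we have $\widehat G_\gamma(y)=\vartheta\,\widehat g(x)$.

\emph{Part 1. The gain in one step.} Assume that $\widehat G_\gamma\le\widehat K_n$ on $(0,\infty)$. Let $N\ge1$ and suppose that $x\le1/N$. We apply Proposition \ref{low} with $G=G_\gamma$ and
\[
F(t)=\vartheta e^{-\gamma t}\int_0^{Nx}\alpha z^{\alpha-1}e^{-zt}\,dz=\vartheta e^{-\gamma t}(Nx)^\alpha g(Nxt).
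\]
Put $p=x/(y+2\gamma)\in[1/2,1]$. Since $z\,\widehat{g^2}(z)$ is nondecreasing,
\[
\widehat{F^2}(y)=\vartheta^2(Nx)^{2\alpha-1}\,\widehat{g^2}\Bigl(\frac{y+2\gamma}{Nx}\Bigr)
\ge p\,\vartheta^2x^{2\alpha-1}\cdot N^{2\alpha-1}\widehat{g^2}(1/N).
\]
The last factor tends to $\kappa^2\Gamma(1-2\alpha)$ as $N\to\infty$. On the other hand, $y(y+2\gamma)\le x^2$ gives $y\le px$. So, by \eqref{g},
\[
y\,\widehat G_\gamma(y)^2\le p\,\vartheta^2x^{2\alpha-1}\cdot\kappa^2\Gamma(1-\alpha)^2 .
\]
We can thus fix $N$ large and $\delta$ small, depending only on $\alpha$ and $\lambda$, so that
\[
\lambda B-y\widehat G_\gamma^2\ge c_1\vartheta^2x^{2\alpha-1}
\]
for some $c_1>0$. We also have
\[
B\le C\vartheta^2x^{2\alpha-1},\qquad\widehat G_\gamma\le C\vartheta x^{\alpha-1},\qquad
1/\Lambda\le C\vartheta x^\alpha,\qquad y\widehat G_\gamma\le\vartheta .
\]
Inequality \eqref{loweq} becomes
\[
\widehat K_{n+r}(y)\ge\widehat G_\gamma(y)+\bigl(c_1\sigma_r-C-C_r(\eps+\vartheta)\bigr)\vartheta^2x^{2\alpha-1}-Cr\eps\,\vartheta x^{\alpha-1}.
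\]
Fix $r$ large, and then $\vartheta$ and $\eps_0$ small, so that the bracket is at least $2$. Put $C_2=Cr/\vartheta$. If $\gamma^\alpha\ge C_2\eps$, we obtain
\begin{equation}\label{gain}
\widehat K_{n+r}(y)\ge\widehat G_\gamma(y)+\vartheta^2x^{2\alpha-1}\qquad(x\le1/N).
\end{equation}

\emph{Part 2. Iteration.} Let $\gamma_j=(1+c_2j)^{-1/\alpha}$, with $c_2$ small. Then $\gamma_{j+1}\ge\gamma_j/2$ and $\gamma_j-\gamma_{j+1}\le(c_2/\alpha)\gamma_j^{1+\alpha}$. We claim that
\[
\widehat K_n\ge\widehat G_{\gamma_j}\quad\text{on }(0,\infty),\qquad\text{for all }n\ge jr,
\]
provided that $\gamma_j^\alpha\ge C_2\eps$.

Testing \eqref{var} with multiples of $\varphi(X_o)$ gives $\widehat K_n(y)\ge1/(y+C)$ for all $n$. Also $\widehat G_\gamma(y)\le\vartheta/(y+\gamma)$. If $\vartheta$ was chosen small enough, these two bounds prove the claim for $j=0$. They also prove the step from $j$ to $j+1$ when $x=y+\gamma_j\ge1/N$.

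When $x\le1/N$, we use $|\widehat g\,'(z)|\le\widehat g(z)/z\le Cz^{\alpha-2}$. For $c_2$ small this gives
\[
\widehat G_{\gamma_{j+1}}(y)-\widehat G_{\gamma_j}(y)\le Cc_2\,\vartheta\,\gamma_j^{1+\alpha}x^{\alpha-2}\le\vartheta^2x^{2\alpha-1}.
\]
The step then follows from \eqref{gain}, and the claim is proved.

Finally, take $\eps_0\le1/(2C_2)$, and let $j$ be the integer part of $\min\{h/r,\,1/(2c_2C_2\eps)\}$. Then $\gamma_j^\alpha\ge C_2\eps$ and $\gamma_j\le C\ell^{-1/\alpha}$. Since $\widehat g(z)\ge cz^{\alpha-1}$ for $z\le2$, the theorem follows.
\end{proof}

\subsection{The relaxation time}

\begin{theorem}\label{main}
Assume (H1) and (H2), and let $a$ solve \eqref{mct}. For every $\eta>0$ there are $C,\eps_0>0$ such that, for all $h\ge1$ and $0\le\eps\le\eps_0$,
\[
C^{-1}\ell^{\,1/a-\eta}\le\trel(h,\eps)\le C\,\ell^{\,1/a+\eta},\qquad\ell=\min(h,1/\eps).
\]
In particular, $\trel(h,0)=h^{1/a+o(1)}$.
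\end{theorem}

\begin{proof}
\emph{Part 1. Upper bound.} Fix $\alpha<a$, let $G$ be given by Theorem \ref{upper}, and let $\gamma>0$ be small. Call $R>0$ \emph{admissible at height $n$} if, in each of the systems defining $K_n^s$,
\[
|Df|^2\le R\,Q_{-\gamma}(f)\qquad\text{for all }f .
\]
This forces $Q_{-\gamma}\ge0$, so these systems have spectral gap at least $\gamma$.

Suppose that $R\le\gamma^{\alpha-1}$ is admissible at height $n$, and use the decomposition \eqref{split} with $r=1$. For $|A|\ge2$ we have $\EE(f_A^\omega)\ge2\gamma\|f_A^\omega\|^2$, hence $Q_\gamma(f_A^\omega)\le3Q_{-\gamma}(f_A^\omega)$. By Lemma \ref{tools},
\[
|D^{\otimes A}f_A^\omega|^2\le\widehat{G^{|A|}}(\gamma)\,Q_\gamma(f_A^\omega)\le C\gamma^{2\alpha-1}Q_{-\gamma}(f_A^\omega).
\]
Put
\[
W=\Etop(f)+\E^s\sum_{A\ne\emptyset}Q_{-\gamma}(f_A^\omega)\ge0 .
\]
Lemma \ref{rep} with $m=0$ and the Cauchy--Schwarz inequality give
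\[
|Df|^2\le R'W,\qquad R'=(1-\eps)R+C\gamma^{2\alpha-1}\le C\gamma^{\alpha-1}.
\]
Since $f_\emptyset^\omega=\E[f\mid X_o=\omega]$, we have $\Var^s(f_\emptyset^\omega)\le C|Df|^2$. For $\mu_{n+1}^s$-centered $f$, identity \eqref{split} therefore yields
\[
Q_{-\gamma}(f)=W-\gamma\Var^s(f_\emptyset^\omega)\ge(1-C\gamma R')W .
\]
Now $\gamma R'\le C\gamma^\alpha$ is small, and $\gamma R'^2\le C\gamma^{2\alpha-1}$. Hence $(1-\eps)R+C_1\gamma^{2\alpha-1}$ is admissible at height $n+1$, for some constant $C_1$.

Enlarging $C_1$ if necessary, $C_1\gamma^{2\alpha-1}$ is admissible at height $0$. Up to height $h$, the iterates are at most $2C_1\ell\gamma^{2\alpha-1}$. This is at most $\gamma^{\alpha-1}$ if $\gamma^\alpha=c/\ell$ with $c$ small, so the induction reaches height $h$. Thus $\trel\le C\ell^{1/\alpha}$, and $\alpha<a$ was arbitrary.

\emph{Part 2. Lower bound.} Let $\alpha_-<a<\alpha_+<1/2$, and let $\gamma$ be the spectral gap of $\EE_{\mu_h}$. The spectral theorem gives $\widehat K_h(0+)\le2\widehat K_h(\gamma)$. By Theorems \ref{lower} and \ref{upper},
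\[
c\,\ell^{(1-\alpha_+)/\alpha_+}\le\widehat K_h(0+)\le C\gamma^{\alpha_--1}.
\]
Hence $\trel\ge c\,\ell^{z}$ with $z=(1-\alpha_+)/(\alpha_+(1-\alpha_-))$. This tends to $1/a$ as $\alpha_\pm\to a$.
\end{proof}

\begin{remark}
The condition $\lambda<1$ cannot be dropped. For a two-state chain with $\lambda\ge1$, Theorem \ref{lower} applies to every $\alpha\in(0,1/2)$. Since $\widehat K_h(0+)\le C\trel$, the critical relaxation time then grows faster than every power of $h$.
\end{remark}

\subsection{Decay of the autocorrelation}

Let $(X(t))_{t\ge0}$ be the stationary Glauber dynamics on $\T_h$. For $\varphi\in V$ with $|\varphi|=1$, put
\[
\Phi(t)=\Cov\bigl(\varphi(X_o(0)),\varphi(X_o(t))\bigr).
\]

\begin{theorem}\label{auto}
Assume (H1) and (H2). For every $\eta\in(0,a)$ there are $C,\eps_0>0$ such that, for all $h\ge1$, $\eps\le\eps_0$ and $1\le t\le\ell^{\,1/a-\eta}$,
\[
C^{-1}t^{-a-\eta}\le\Phi(t)\le C\,t^{-a+\eta}.
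\]
The upper bound holds for all $t\ge1$.
\end{theorem}

\begin{proof}
The function $\Phi$ is CM, and $\widehat\Phi$ is comparable to $\langle\varphi,\widehat K_h\varphi\rangle$. For $\alpha_-<a$, Theorem \ref{upper} gives
\[
\Phi(t)\le Ct^{-1}\widehat\Phi(1/t)\le Ct^{-\alpha_-}.
\]

For the lower bound, choose $q>1$ close to $1$. Then choose $\alpha_-<a<\alpha_+$ close enough to $a$ that
\[
q(1-\alpha_+)>1-\alpha_-,\qquad q\alpha_+\le a+\eta,\qquad q(1/a-\eta)\le1/\alpha_+ .
\]
Put $y=t^{-q}$, so that $y\ge\ell^{-1/\alpha_+}$. By Theorem \ref{lower} and the monotonicity of $\Phi$,
\[
c\,t^{-q\alpha_+}\le y\widehat\Phi(y)\le y\int_0^t\Phi(t')\,dt'+\Phi(t)\le Ct^{1-\alpha_--q}+\Phi(t).
\]
For large $t$, the first term on the right is negligible compared with the left-hand side. For bounded $t$, Jensen's inequality gives $\Phi(t)\ge e^{-t}$.
\end{proof}

\section{Application: the Ising and Potts models}\label{app}

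\subsection{The Ising model in a field}

For $S=\{+,-\}$, the measure $\mu_h$ is an Ising measure with constant coupling and magnetization $\zeta$ at every vertex. Its external field is constant except at the root and at the leaves, where it includes the boundary field. Hypothesis (H1) reads $0<\zeta^2<1/3$. With $\theta_c=b^{-1/2}$, hypothesis (H2) is known in two situations:
\begin{itemize}
\item[(a)] for every $b\ge2$, when $|\zeta|$ is less than some $\zeta_0(b)>0$ (Borgs, Chayes, Mossel and Roch \cite{BCMR});
\item[(b)] for every $\zeta^2<1/3$, when $b$ is larger than some $b_0(\zeta)$ (Liu and Ning \cite{LN}).
\end{itemize}

\begin{corollary}\label{ising}
Let $0<\zeta^2<1/3$. In situations (a) and (b), the critical relaxation time is $h^{z+o(1)}$, where $z=1/a$ and
\[
\frac{\Gamma(1-a)^2}{\Gamma(1-2a)}=\frac{2\zeta^2}{1-\zeta^2}.
\]
As $\zeta\to0$, we have $z=2+\frac4\pi\zeta^2+O(\zeta^4)$. Every $z\in(2,\infty)$ occurs for some $\zeta$ and $b$.
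\end{corollary}

\begin{proof}
Apply Theorem \ref{main}. As $\zeta^2$ ranges over $(0,1/3)$, the parameter $\lambda$ ranges over $(0,1)$ and $a$ over $(0,1/2)$. Near $a=1/2$, the left-hand side of \eqref{mct} equals $\pi(1-2a)+O((1-2a)^2)$.
\end{proof}

\begin{remark}
On every regular tree with $b\ge2$, an arbitrarily small magnetization thus pushes the critical exponent above the value $2$ proposed in \cite{DLP} for the symmetric model. The normalized two-point function is $\theta^{\operatorname{dist}(u,v)}$ for every $\zeta$. The dynamical exponent is therefore not determined by the correlation matrix of the spins.
\end{remark}

\subsection{The three-state Potts model}

Sly \cite{Sly} proved (H2) for the three-state Potts chain, for both signs of $\theta_c$, when $b$ is large enough. For $\lambda=1/2$, equation \eqref{mct} has the root $a=0.39526\ldots$. Theorems \ref{main} and \ref{auto} give the following.

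\begin{corollary}\label{potts}
For all large $b$, the ferromagnetic and antiferromagnetic three-state Potts models satisfy
\[
\trel(h,\eps)=\min(h,1/\eps)^{z+o(1)},\qquad z=1/a=2.5299\ldots,
\]
and the autocorrelation of the root decays with exponent $a$.
\end{corollary}

\begin{remark}
The same conclusion holds for any other degree at which $P$ is positive and (H2) holds. Our method gives exponents only, since $r$ must grow as $\alpha$ approaches $a$. We do not treat hard constraints or the total-variation mixing time.
\end{remark}

\appendix

\section{Proofs of the recursive inequalities}\label{A}

\subsection{Proof of Lemma \ref{rep}}\label{A1}

\emph{Part 1. Two expansions.} Let $\varrho$ be the law under which the $b^r$ subtrees are independent with law $\mu_n$. Given $\omega$, their actual law has density $\prod_u(1+k_u)$ with respect to $\varrho$. Here
\[
k_u=P(\omega(u^-),\cdot)/\nu-1\in V
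\]
is evaluated at $X_u$. Every function $H$ of $(X_u)_{u\in\G_r}$ has two unique expansions,
\[
H=\sum_AH_A=\sum_AH_{A,\omega}\prod_{u\notin A}(1+k_u),\qquad H_A,\,H_{A,\omega}\in V^{\otimes A}.
\]
The second is obtained from the first by writing $1=(1+k_u)-k_u$, which can only enlarge the sets $A$. In particular, if $H_A=0$ for $|A|\le1$, then $H_{A,\omega}=H_A$ for $|A|\le2$. Since $D$ vanishes on constants,
\begin{equation}\label{pair}
\varrho\bigl(H\,f(\omega,\cdot)\bigr)=\sum_A\langle H_{A,\omega},D^{\otimes A}f_A^\omega\rangle .
\end{equation}

\emph{Part 2. Construction.} Let $Z$ be the density, with respect to $\varrho$, of the marginal on the subtrees of the signed measure $\varphi(X_o)\mu_{n+r}$. It depends only on $(X_u)_{u\in\G_r}$. By Lemma \ref{mom}(i),
\[
Z_\emptyset=0,\qquad Z_{\{u\}}=\theta^r\varphi,\qquad Z_{\{u,v\}}=e_{uv}J\varphi .
\]
Note that $Y=\theta^r\sum_u\langle k_u,\varphi\rangle$ is a function of $\omega$. Define
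\begin{gather*}
\xi=m(Y-\E^sY),\qquad\chi_u=\theta^r\varphi-\E^s[\xi k_u]\in V,\\
U^\omega=\xi\prod_u(1+k_u)+\sum_u\chi_u\prod_{v\ne u}(1+k_v),\qquad R=Z-\E^s[U^\omega],
\end{gather*}
where $\E^s$ averages over $\omega$ only. Finally put
\[
\psi_A^\omega=(U^\omega+R)_{A,\omega}.
\]
These tensors are bounded by $C_r$.

By construction, $\E^s[U^\omega+R]=Z$. Hence the linear functional
\[
f\longmapsto\langle Df,\varphi\rangle-\E^s\,\varrho\bigl((U^\omega+R)f(\omega,\cdot)\bigr)
\]
vanishes on functions of the subtrees alone. Its density with respect to $\mu^s_{n+r}$ is bounded by $C_r$. Lemma \ref{top} and \eqref{pair} now give \eqref{repeq}.

\emph{Part 3. The terms of low degree.} We have $R_\emptyset=-\E^s\xi=0$ and
\[
R_{\{u\}}=\theta^r\varphi-\E^s[\xi k_u]-\chi_u=0 .
\]
By Part 1, it follows that
\[
\psi^\omega_\emptyset=\xi,\qquad\psi^\omega_{\{u\}}=\chi_u,\qquad\psi^\omega_{\{u,v\}}=R_{\{u,v\}} .
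\]
The first identity of the lemma is immediate. Next,
\[
\sum_u|\chi_u|^2=(b\theta^2)^r-2\,\E^s[\xi Y]+\sum_u|\E^s[\xi k_u]|^2\le(1-\eps)^r-2m\Var^s(Y)+C_rm^2 .
\]
Finally, $\E^sk_u=\theta^rk$ with $k=P(s,\cdot)/\nu-1$. Therefore
\[
R_{\{u,v\}}=e_{uv}J\varphi-\theta^{2r}(\varphi\otimes k+k\otimes\varphi)+O(C_rm).
\]
By \eqref{J} and Lemma \ref{mom}(ii), the first term has $\ell^2$ norm at most $\sqrt{\lambda\sigma_r}$ over the pairs $\{u,v\}$. The second has $\ell^2$ norm at most $C$, since there are fewer than $b^{2r}$ pairs and $b^{2r}\theta^{4r}\le1$. The triangle inequality gives the last bound of the lemma. \qed

\subsection{Proof of Proposition \ref{low}}\label{A2}

Fix $\varphi\in V$ with $|\varphi|=1$, and write $\widehat G$ for $\widehat G(y)$.

\emph{Part 1. Test functions on one and on two subtrees.} By Lemma \ref{tools}(ii), there is a $\mu_n$-centered function $\phi$ with
\[
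D\phi=\widehat G\varphi,\qquad Q_y(\phi)\le\widehat G .
\]
Now modify the system defining $K_n$: replace its squared norm by $\|f\|^2+\Lambda|Df|^2$, and keep $\EE$ and $D$. Call the new response $K^\Lambda$. The minimum of $Q_z(f)$ under the constraint $Df=\chi$ is $\langle\chi,\widehat K_n(z)^{-1}\chi\rangle$. So \eqref{var} gives, for all $z>0$,
\[
\widehat{K^\Lambda}(z)=\bigl(\widehat K_n(z)^{-1}+\Lambda z\bigr)^{-1}
\ge\frac{\widehat F(z)}{1+\Lambda z\widehat F(z)}\ge\frac{\widehat F(z)}{1+\delta}.
\]
By Lemma \ref{tools}(iii), the product of two copies of the modified system has a response whose transform at $y$ is at least $B$. Apply Lemma \ref{tools}(ii) to this product and to the tensor $J\varphi$, and expand the modified form. We get a function $w$ of two subtrees, centered in each of them, such that
\begin{equation}\label{w}
D^{\otimes2}w=B\,J\varphi,\qquad Q_y(w)+\Lambda\,Q_y(\tilde w)\le2\lambda B .
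\end{equation}
Here $\tilde w=(I\otimes D)w$ is a $V$-valued function of the first subtree, and $Q_y$ refers to the unmodified systems. Since $J\varphi$ is symmetric, convexity allows us to take $w$ symmetric.

\emph{Part 2. The test function on $\T_{n+r}$.} Let $\phi_u$ be $\phi$ evaluated on the subtree rooted at $u\in\G_r$, and define $w_{uv}$ likewise. Put
\[
f=f_1+f_2,\qquad f_1=\theta^r\sum_u\phi_u,\qquad f_2=\sum_{\{u,v\}}e_{uv}w_{uv},\qquad\Sigma=\sum_{\{u,v\}}e_{uv}^2 .
\]
Given $(X_u)_{u\in\G_r}$, the subtrees are independent. The conditional mean of $\phi_u$ is $\widehat G\varphi(X_u)$, and that of $w_{uv}$ is $B\,J\varphi(X_u,X_v)$. By Lemma \ref{mom}(i) and \eqref{J},
\begin{equation}\label{lin}
\langle Df,\varphi\rangle=(1-\eps)^r\widehat G+2\lambda\Sigma B .
\end{equation}
Write $[f,f']=\E[yff'+\nabla f\cdot\nabla f']$. Centering $f$ does not change $Df$ and can only decrease $[f,f]$. So \eqref{var} gives
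\begin{equation}\label{test}
\langle\varphi,\widehat K_{n+r}(y)\varphi\rangle\ge2\langle Df,\varphi\rangle-[f,f].
\end{equation}

\emph{Part 3. The quadratic terms.} We sort the terms of $[f,f]$ by the subtrees that their two factors share. If they share none, the gradient term vanishes.

(a) We have $[\phi_u,\phi_u]\le\widehat G$, and $[\phi_u,\phi_v]=y\widehat G^2\rho_{uv}$ for $u\ne v$. Since $\theta^{2r}\rho_{uv}=e_{uv}^2$, Lemma \ref{mom}(ii) gives
\[
[f_1,f_1]\le(1-\eps)^r\widehat G+\sigma_r\,y\widehat G^2 .
\]

(b) The joint law of the subtrees at $u$ and $v$ has density at most $1+C\rho_{uv}$ with respect to $\mu_n\otimes\mu_n$. By \eqref{w} and Lemma \ref{mom}(ii), the diagonal terms of $[f_2,f_2]$ add up to at most $2\lambda\Sigma B+CB$.

(c) For distinct $u,v,v'$, average over the subtrees at $v$ and $v'$ given their root spins. This commutes with the gradient in the subtree at $u$. It replaces $w_{uv}$ and $w_{uv'}$ by $\tilde w$, evaluated at the states $X_v$ and $X_{v'}$. Hence
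\[
|[w_{uv},w_{uv'}]|\le C\,Q_y(\tilde w)\le CB/\Lambda .
\]
Two disjoint pairs give at most $CyB^2$. This is also at most $CB/\Lambda$, because $yB\le F(0)^2\le1/\Lambda$. The off-diagonal terms of $[f_2,f_2]$ therefore add up to at most $C_rB/\Lambda$.

(d) In $[\phi_u,w_{uv}]$, first average over the subtree at $v$ given $X_v$. Then average $X_v$ given the subtree at $u$. By Lemma \ref{mom}(i), the second step produces the factor $\rho_{uv}$. The Cauchy--Schwarz inequality gives
\[
|[\phi_u,w_{uv}]|\le C\rho_{uv}\sqrt{Q_y(\phi)\,Q_y(\tilde w)}\le C\rho_{uv}\sqrt{B\widehat G/\Lambda}.
\]
For $u'\notin\{u,v\}$ we have $|[\phi_{u'},w_{uv}]|\le Cy\widehat GB$. By Lemma \ref{mom}(ii),
\[
|[f_1,f_2]|\le C\sqrt{B\widehat G/\Lambda}+C_r\,y\widehat GB .
\]

Insert \eqref{lin} and (a)--(d) in \eqref{test}. Since $2\Sigma\ge\sigma_r-C_r\eps$ and $(1-\eps)^r\ge1-r\eps$, we obtain \eqref{loweq}. \qed

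\section{Elementary tools}\label{B}

\begin{lemma}\label{tools}
Let $K$ be the response of a system, and let $y,\beta>0$.
\begin{itemize}
\item[(i)] If $\widehat K(y)\le\beta$, then $|Df|^2\le\beta\,Q_y(f)$ for all $f$.
\item[(ii)] If $\widehat K(y)\ge\beta$, then for every $\chi$ there is $f$ with $Df=\beta\chi$ and $Q_y(f)\le\beta|\chi|^2$.
\item[(iii)] Let $G$ be CM. If the responses of $l$ systems satisfy $\widehat K_i\le\widehat G$ on $(0,\infty)$, then the response $K$ of their product satisfies $\widehat K\le\widehat{G^l}$ on $(0,\infty)$. The same holds with all inequalities reversed.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\widehat K(y)=D(y+L)^{-1}D^*$, which gives \eqref{var} and (i). For (ii), take $f=\beta(y+L)^{-1}D^*\widehat K(y)^{-1}\chi$.

For (iii), the response of the product is $K_1\otimes\dots\otimes K_l$. Suppose that $H(t)=\int e^{-xt}\,\mathsf m(dx)$, where the measure $\mathsf m$ takes positive semidefinite values. Then
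\[
\widehat{H\otimes K_i}(y)=\int\mathsf m(dx)\otimes\widehat K_i(y+x),
\]
which is monotone in $\widehat K_i$. Tensor products of responses and of copies of $G$ have the form of $H$. We may therefore replace the factors $K_i$ by $G$, one at a time.
\end{proof}

\begin{lemma}\label{top}
Let $\mu$ be $\mu_n$ or $\mu_n^s$. Let $\Xi$ be a bounded function, orthogonal in $L^2(\mu)$ to all functions that do not depend on the spins of $\T_{r-1}$. Then
\[
|\mu(\Xi f)|\le C_r\|\Xi\|_\infty\,\Etop(f)^{1/2},
\]
where $\Etop$ is the part of $\EE_\mu$ coming from those spins.
\end{lemma}

\begin{proof}
Let $f_0$ be obtained from $f$ by setting those spins to a fixed configuration. Then $\mu(\Xi f)=\mu(\Xi(f-f_0))$. Write $f-f_0$ as a sum of at most $|\T_{r-1}|$ single-spin increments. Since $P$ is positive, changing spins in $\T_{r-1}$ changes the weight of a configuration by a factor at most $C_r$. Hence $\mu((f-f_0)^2)\le C_r\Etop(f)$.
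\end{proof}

\begin{thebibliography}{99}

\bibitem{BKMP} N. Berger, C. Kenyon, E. Mossel and Y. Peres (2005). Glauber dynamics on trees and hyperbolic graphs. \emph{Probab. Theory Related Fields} \textbf{131} 311--340.

\bibitem{BDG} S. V. Bitseki Penda, H. Djellout and A. Guillin (2014). Deviation inequalities, moderate deviations and some limit theorems for bifurcating Markov chains with application. \emph{Ann. Appl. Probab.} \textbf{24} 235--291.

\bibitem{BCMR} C. Borgs, J. Chayes, E. Mossel and S. Roch (2006). The Kesten--Stigum reconstruction bound is tight for roughly symmetric binary channels. In \emph{Proc. 47th IEEE FOCS} 518--530.

\bibitem{CFL} F. Caltagirone, U. Ferrari, L. Leuzzi, G. Parisi, F. Ricci-Tersenghi and T. Rizzo (2012). Critical slowing down exponents of mode coupling theory. \emph{Phys. Rev. Lett.} \textbf{108} 085702.

\bibitem{CPR} F. Caltagirone, G. Parisi and T. Rizzo (2012). Dynamical critical exponents for the mean-field Potts glass. \emph{Phys. Rev. E} \textbf{85} 051504.

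\bibitem{CMRT} N. Cancrini, F. Martinelli, C. Roberto and C. Toninelli (2012). Mixing time of a kinetically constrained spin model on trees: power law scaling at criticality. arXiv:1211.5974.

\bibitem{DLP} J. Ding, E. Lubetzky and Y. Peres (2010). Mixing time of critical Ising model on trees is polynomial in the height. \emph{Comm. Math. Phys.} \textbf{295} 161--207.

\bibitem{Gotze} W. G\"otze (2009). \emph{Complex Dynamics of Glass-Forming Liquids: A Mode-Coupling Theory}. Oxford Univ. Press.

\bibitem{Guyon} J. Guyon (2007). Limit theorems for bifurcating Markov chains. Application to the detection of cellular aging. \emph{Ann. Appl. Probab.} \textbf{17} 1538--1569.

\bibitem{KS} H. Kesten and B. P. Stigum (1966). Additional limit theorems for indecomposable multidimensional Galton--Watson processes. \emph{Ann. Math. Statist.} \textbf{37} 1463--1481.

\bibitem{LQSY} C. Landim, J. Quastel, M. Salmhofer and H.-T. Yau (2004). Superdiffusivity of asymmetric exclusion process in dimensions one and two. \emph{Comm. Math. Phys.} \textbf{244} 455--481.

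\bibitem{LN} W. Liu and N. Ning (2019). Large degree asymptotics and the reconstruction threshold of the asymmetric binary channels. \emph{J. Stat. Phys.} \textbf{174} 1161--1188. See also arXiv:1712.00395.

\bibitem{MSW} F. Martinelli, A. Sinclair and D. Weitz (2004). Glauber dynamics on trees: boundary conditions and mixing time. \emph{Comm. Math. Phys.} \textbf{250} 301--334.

\bibitem{SK} OpenAI (2026). Critical mixing in the Sherrington--Kirkpatrick model. Preprint, github.com/openai/math.

\bibitem{PRR} G. Parisi, F. Ricci-Tersenghi and T. Rizzo (2014). Diluted mean-field spin-glass models at criticality. \emph{J. Stat. Mech.} P04013.

\bibitem{PR} G. Perrupato and T. Rizzo (2022). Exact dynamical equations for kinetically-constrained-models. arXiv:2212.05132.

\bibitem{RSVVY} R. Restrepo, D. \v{S}tefankovi\v{c}, J. C. Vera, E. Vigoda and L. Yang (2010). Phase transition for Glauber dynamics for independent sets on regular trees. arXiv:1007.2255.

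\bibitem{Sly} A. Sly (2011). Reconstruction for the Potts model. \emph{Ann. Probab.} \textbf{39} 1365--1406.

\bibitem{SZ} H. Sompolinsky and A. Zippelius (1982). Relaxational dynamics of the Edwards--Anderson model and the mean-field theory of spin-glasses. \emph{Phys. Rev. B} \textbf{25} 6860--6875.

\bibitem{TVVY} P. Tetali, J. C. Vera, E. Vigoda and L. Yang (2009). Phase transition for the mixing time of the Glauber dynamics for coloring regular trees. arXiv:0908.2665.

\end{thebibliography}

\end{document}
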